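\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\rgr}{gr-\!}
\DeclareMathOperator{\rqgr}{qgr-\!}
\newcommand{\zed}{{\mathbb Z}}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\sG}{{\mathcal G}}

\title{Graded domains, finite fields, and Artin's conjecture}
\author{Claude}
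\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a graded domain of GK-dimension 3, Artin's conjecture predicts the degree zero part of its graded quotient ring. By counting extensions of curves on the associated noncommutative surface, we prove:

\medskip
\noindent{\bf Theorem.}
{\it Let $A$ be a noetherian connected graded domain of GK-dimension 3 over $\Fbar$. Suppose that $A$ has a balanced dualizing complex, and that its modules have Hilbert polynomials and satisfy Grothendieck vanishing. Then $A$ satisfies a polynomial identity.}
\medskip

This is Artin's conjecture over the algebraic closure of a finite field. The surface is not assumed to be smooth or to have any points.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the birational classification of graded domains. If $A$ is a connected graded Ore domain over a field $k$, with graded quotient ring $Q$, then the division ring $D(A)=Q_0$ is called the {\em function field} of $A$. It is unchanged by the twists of Zhang \cite{Zh}. More generally, Sierra \cite[Proposition~5.1]{Si} showed that it depends only on the graded module category $\rgr A$. Any classification of graded domains up to equivalence of graded categories must therefore say which division rings occur. For now we assume that $k$ is algebraically closed.

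In 1995, Artin and Stafford \cite{AS} answered this question in GK-dimension 2: there $D(A)$ is the function field of a commutative curve. Artin \cite{Ar} then proposed an answer in GK-dimension 3, the case of noncommutative projective surfaces. Suppose that $A$ is noetherian, has a good dualizing complex, and has a dimension theory like that of a commutative ring. The conjecture is that $D(A)$ is one of the following:
\begin{itemize}
\item a division algebra that is finite-dimensional over its center;
\item a skew function field $K(t;\sigma,\delta)$, with $K$ the function field of a curve;
\item the function field of a Sklyanin algebra.
\end{itemize}
This conjecture organizes much of noncommutative projective geometry; see \cite{SV}. Over $k=\Fbar$, automorphisms of curves and points of elliptic curves have finite order, and derivations of $K$ are algebraic. All three classes then collapse into the first, and the conjecture says that $D(A)$ is finite-dimensional over its center.

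The evidence so far has come from special classes of rings, such as the regular algebras of dimension three \cite{ATV} and the rational and ruled surfaces of \cite{Ra}. Bell \cite{Be} proved that in positive characteristic a filtered deformation of a two-dimensional commutative domain satisfies a polynomial identity. In each of these cases the surface contains a commutative curve from the outset. Chan and Nyman \cite{CN} have studied smooth surfaces axiomatically, starting from a suitable rational curve. To our knowledge the conjecture has not been proved over any field. One basic difficulty is that a general surface is not known to have a single point.

Our technique produces points by counting. Let $N$ be an irreducible curve, that is, a critical module of GK-dimension 2, and let $0\neq a\in A$ be homogeneous of positive degree. An Euler characteristic calculation gives nonsplit extensions of $A/aA$ by $N(-s)$ for all $s$. If $N$ has too few rational functions, then these extensions yield infinitely many distinct members of a bounded family, and over a finite field this is impossible. So every irreducible curve carries a pencil of points. The degree of this pencil depends at first on the field of definition of $N$. A second argument, modeled on the Wronskian, gives a uniform bound for infinitely many curves.

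We call $A$ a {\em surface} if it is a noetherian connected graded domain of GK-dimension 3 with a balanced dualizing complex, and if each finitely generated graded module $M$ has two properties familiar from projective geometry: the Euler characteristic $\chi(M(m))$ is a polynomial in $m$, and $H^i(M)$ vanishes when $i$ exceeds the degree of this polynomial. This is the form in which we use Artin's hypotheses; see Definition~\ref{def-surface}.

We prove:

\begin{theorem}\label{ithm}
{\em (Theorem~\ref{thm-D}, Theorem~\ref{thm-PI})}
Let $A$ be a surface over $\Fbar$. Then:

(1) The function field $D(A)$ is finite-dimensional over its center.

(2) The ring $A$ satisfies a polynomial identity, and the center of $D(A)$ is a finitely generated field of transcendence degree 2.
\end{theorem}

We do not assume that $A$ is generated in degree 1, strongly noetherian, Gorenstein, or smooth, or that it has a normal element. In particular, the theorem applies to every integral surface in a quantum projective space:

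\begin{corollary}\label{icor}
{\em (Corollary~\ref{cor-regular})}
Let $S$ be a noetherian, Cohen--Macaulay, Artin--Schelter regular algebra over $\Fbar$ with Hilbert series $(1-t)^{-r}$. Then every graded factor domain of $S$ of GK-dimension 3 satisfies a polynomial identity.
\end{corollary}

Theorem~\ref{ithm} fails over every other algebraically closed field, and also in GK-dimension 5; see Example~\ref{eg-sharp}. Artin's conjecture is most often considered in characteristic zero, and we do not settle it there.

Several steps adapt classical ideas. Lemmas~\ref{lem-quot} and \ref{lem-bounded} are finite field versions of Grothendieck's lemma and of the boundedness of semistable sheaves \cite{HL}. Proposition~\ref{prop-wronskian} is suggested by the Fuchs relation for differential equations and by the Darboux--Jouanolou theorem on invariant curves \cite{Jo}. Lemma~\ref{lem-avoid} is a finiteness statement for links between prime ideals, in the sense of \cite{Ja}.

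{\bf Notation.} Noetherian means left and right noetherian. Ideals are two-sided unless we say otherwise, and all ideals and modules are graded. Modules are right modules unless a side is specified. The shift $M(m)$ is given by $M(m)_i=M_{m+i}$. We write $X=\rqgr A$ for the category of finitely generated graded modules modulo the finite-dimensional ones. We use the same letter for a module and its image in $X$, except that the image of $A$ is written $\sO$. Undecorated $\Hom$ and $\Ext$ are taken in $X$, and $H^i(M)=\Ext^i(\sO,M)$.

\section{Surfaces and their curves}\label{sec-surfaces}

In this section we state our hypotheses precisely, set up the language of points and curves, and prove a quadratic bound on the genus of a curve. The field $k$ is arbitrary here.

Let $A$ be a noetherian connected graded $k$-algebra with a balanced dualizing complex \cite{Ye}. By \cite[Theorem~6.3]{VdB}, this is equivalent to asking that $A$ satisfy the $\chi$ conditions and have finite cohomological dimension on both sides. The results of \cite[Sections~3 and 7]{AZ} then give:

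\smallskip
(F) The spaces $\Ext^i(M,N)$ are finite-dimensional. For each finitely generated $M$ and all $m\gg0$, the map $M_m\to H^0(M(m))$ is bijective and $H^i(M(m))=0$ for $i>0$.
\smallskip

Put $\chi(M)=\sum_i(-1)^i\dim_kH^i(M)$. This is additive on exact sequences, and $\chi(M(m))=\dim_kM_m$ for $m\gg0$.

\begin{definition}\label{def-surface}
A {\em surface} is a noetherian connected graded domain $A$ of GK-dimension 3, with a balanced dualizing complex, such that every finitely generated left or right module $M$ satisfies:

(S1) $\chi(M(m))$ is a polynomial function of $m\in\zed$.

(S2) $H^i(M)=0$ for $i>\dim M$, where $\dim M$ is the degree of this polynomial. (The zero polynomial has degree $-1$.)
\end{definition}

From now on $A$ is a surface. The definition is left-right symmetric. Note that $\dim M\leq0$ exactly when the Hilbert function of $M$ is bounded.

Let $\sZ\subset\sC$ be the Serre subcategories of $X$ consisting of the objects of dimension at most $0$ and at most $1$. We call the objects of $\sC$ {\em curves}. For a curve $M$ we write
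\[ \chi(M(m))=e(M)m+\chi(M). \]
The {\em multiplicity} $e(M)$ is a nonnegative integer, and it vanishes exactly when $M\in\sZ$. For $Z\in\sZ$ we put $\deg Z=\chi(Z)$. This equals $\dim_kH^0(Z(m))$ for every $m$, and it is positive unless $Z=0$. Thus the objects of $\sZ$ have finite length. We call the simple ones {\em points}.

Let $d/2$ be the leading coefficient of $\chi(\sO(m))$, so that $d$ is a positive integer. For $0\neq a\in A_n$ with $n>0$, put $M_a=A/aA$. There is an exact sequence
\begin{equation}\label{eq-Ma}
0\to\sO(-n)\to\sO\to M_a\to0,
\end{equation}
so $M_a$ is a curve of multiplicity $nd$. Hence every proper quotient of $\sO$ is a curve. Applying $\Hom(-,N)$ to the first map in \eqref{eq-Ma} gives right multiplication by $a$, from $H^0(N)$ to $H^0(N(n))$.

A curve is {\em pure} if it has no nonzero subobject in $\sZ$. A subobject $M'\subseteq M$ is {\em saturated} if $M/M'$ is pure. A curve $N$ is {\em critical} if $e(N)>0$ and every proper quotient of $N$ lies in $\sZ$. A critical curve is pure, its nonzero subobjects are critical, and any nonzero map from it to a pure curve is injective.

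Let $\sG=\sC/\sZ$. Each curve $M$ has length at most $e(M)$ in $\sG$, and its subobjects in $\sG$ correspond to its saturated subobjects in $X$. The simple objects of $\sG$ are represented by the critical curves. If $N$ is critical and $M\in X$, then
\[ \Hom_{X/\sZ}(M,N)=\bigcup\Hom(M',N), \]
where $M'$ runs over the subobjects of $M$ with $M/M'\in\sZ$. We think of the division algebra $\End_\sG(N)$ as the ring of rational functions on $N$.

The {\em gonality} $\gon N$ of a critical curve $N$ is the least value of $\deg(N/N')$, taken over the nonzero subobjects $N'\subseteq N$ that admit a map $f:N'\to N$ which is not a scalar multiple of the inclusion. It is infinite if there is no such map, and it is invariant under shifting.

\begin{lemma}\label{lem-genus}
There is an integer $C\geq1$ with the following property. Let $I$ be a nonzero right ideal of $A$, and put $E=e(A/I)$. Then $H^2(I(m))=0$ for $m\geq C+E$, and
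\[ \chi(A/I)\geq-CE^2. \]
\end{lemma}

\begin{proof}
By (S2) and local duality \cite[Theorem~4.18]{Ye}, the dualizing complex has no cohomology in degrees below $-3$, and its cohomology $\omega$ in degree $-3$ is a finitely generated module with
\[ H^2(M)^*\cong\Hom_{\rgr A}(M,\omega). \]
The Goldie torsion submodule $T$ of $\omega$ is a curve. Thus $\Hom_{\rgr A}(T,\omega)=0$, and $T=0$. As $A$ is a two-sided Ore domain, $\omega$ embeds in a direct sum of copies of $A(c)$ for some $c$.

If $H^2(I(m))\neq0$, there is therefore a nonzero map $I(m)\to A(c)$, which is necessarily injective. Comparing the linear terms of the two Hilbert polynomials gives $dm-E\leq dc$, and so $m\leq c+E$.

Choose $C_0>\max(c,0)$ so that $H^1(\sO(m))=0$ for $m\geq C_0$. For $m\geq C_0+E$ we have $H^2(I(m))=0$, and hence $H^1((A/I)(m))=0$. Thus $\chi(A/I)+E(C_0+E)\geq0$, and we may take $C=C_0+1$.
\end{proof}

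\section{Curves over finite fields}\label{sec-finite}

For the rest of the paper, $k=\Fbar$. In this section we show that every critical curve has a nonconstant rational function.

Since $A$ is noetherian and connected graded, it is finitely presented. So $A=B\otimes_Fk$ for a finite field $F$ and a graded $F$-algebra $B$. Any given finitely generated module is defined over $F$ once $F$ is large enough. The ring $B$ is a noetherian domain. The $\Ext$ groups in $\rqgr B$ commute with extension of the base field, so (F), (S1), (S2) and Lemma~\ref{lem-genus} hold for $B$. {\em Until Corollary~\ref{cor-finite}, all objects lie in $\rqgr B$}, and we use the notation of Section~\ref{sec-surfaces} for this category.

\begin{lemma}\label{lem-quot}
Let $M$ be a curve or a shift of $\sO$, and fix integers $e$ and $c$. There are only finitely many $K\subseteq M$ such that $M/K$ is a curve with $e(M/K)=e$ and $\chi(M/K)\leq c$. In particular, $\chi$ is bounded below on the quotients of a fixed curve.
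\end{lemma}

\begin{proof}
After shifting, we may assume that $M$ is a curve or that $M=B$. Suppose that $K_1,K_2,\ldots$ are distinct subobjects as in the statement. Represent $M$ by a module, and $K_i$ by a submodule such that $M/K_i$ has no nonzero finite-dimensional submodule.

Each $M_m$ is a finite set. Passing to a subsequence, we may assume that for each $m$ the space $(K_i)_m$ is eventually constant. These limits form a submodule $K$. Since $K$ is finitely generated, $K\subseteq K_i$ for $i\gg0$. Put $G=M/K$ and $L_i=K_i/K$.

Fix a large $m$, so that $G_m=H^0(G(m))$. For $i\gg0$ we have $(L_i)_m=0$. Since $(G/L_i)_m$ embeds in $H^0((G/L_i)(m))$, it follows that $H^0(L_i(m))=0$. We also have $H^2(L_i(m))=0$. If $G$ is a curve, this is (S2). Otherwise $G=B$, and it follows from Lemma~\ref{lem-genus}, as $m\geq C+e$. Hence $\chi(L_i(m))\leq0$, and so
\[ \chi(G(m))\leq\chi((M/K_i)(m))\leq em+c. \]
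This holds for every large $m$. Therefore $G$ is a curve with $e(G)\leq e$. Since $G$ maps onto $M/K_i$, we get $L_i\in\sZ$. Now $H^0(L_i(m))=0$ forces $L_i=0$ in $\rqgr B$. Thus $K_i=K$ for all large $i$, a contradiction.
\end{proof}

\begin{lemma}\label{lem-bounded}
Fix integers $e$, $b$, $c$. Up to isomorphism, there are only finitely many curves $M$ such that $e(M)=e$, $\chi(M)\geq b$, and $\chi(M')\leq c$ for all $M'\subseteq M$.
\end{lemma}

\begin{proof}
Taking $M'=0$, we may assume that $c\geq0$. We use lexicographic induction on $(e,c)$, for all $b$ at once. There is an $m$, depending only on $e$ and $b$, such that $H^0(M(m))\neq0$ for every nonzero $M$ as in the statement. Let $M'$ be the image of a nonzero map $\sO(-m)\to M$. By Lemma~\ref{lem-quot}, there are finitely many possibilities for $M'$.

The quotient $M/M'$ satisfies the hypotheses with the constants $e-e(M')$, $b-\chi(M')$ and $c-\chi(M')$. Either $e(M')>0$, or else $e(M')=0$ and $\chi(M')>0$. By induction there are finitely many possibilities for $M/M'$. Finally, $\Ext^1(M/M',M')$ is a finite set.
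\end{proof}

Two special cases will be useful. First, there are only finitely many points of any given degree. Second, up to shift there are only finitely many critical curves of any given multiplicity. Indeed, we may shift a critical curve $N$ so that $0\leq\chi(N)<e(N)$, and then $\chi(N')\leq\chi(N)$ for all $N'\subseteq N$.

\begin{lemma}\label{lem-miss}
If $\Sigma$ is a finite set of points, there is a nonzero homogeneous $a\in B$ of positive degree such that $\Hom(M_a,p)=0$ for all $p\in\Sigma$.
\end{lemma}

\begin{proof}
We may assume that the members of $\Sigma$ are pairwise nonisomorphic. For each $p\in\Sigma$, choose a basis $s_1,\ldots,s_{r(p)}$ of $H^0(p)$ over $\End(p)$. These sections define an epimorphism $\sO\to\bigoplus_pp^{r(p)}$. By (F), the map $B_n\to\bigoplus_pH^0(p(n))^{r(p)}$ is onto for $n\gg0$. Since $H^0(p(n))$ also has dimension $r(p)$ over $\End(p)$, we can choose a nonzero $a\in B_n$ such that $s_1a,\ldots,s_{r(p)}a$ is a basis of $H^0(p(n))$ for each $p$. Then $a$ acts injectively on each $H^0(p)$.
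\end{proof}

\begin{lemma}\label{lem-height}
Let $N$ be a critical curve with $\End_\sG(N)$ finite. There is an $L$ such that, whenever $N(s)\subseteq N'$ with $s\in\zed$ and $N'$ critical, every composition factor of $N'/N(s)$ has degree at most $L$.
\end{lemma}

\begin{proof}
Let $\sZ_L$ be the Serre subcategory of $\sZ$ generated by the points of degree at most $L$. Call an isomorphism in $\sG$ between critical curves {\em $L$-good} if it comes from an isomorphism in $\sC/\sZ_L$. Every isomorphism is $L$-good for some $L$, and the $L$-good isomorphisms are closed under composition, inversion and shifting.

The pairs $(s,\phi)$, where $\phi:N\to N(s)$ is an isomorphism in $\sG$, form a group $\Gamma$. The map $\Gamma\to\zed$ has finite kernel, so $\Gamma$ is finitely generated. By Lemma~\ref{lem-bounded}, there are critical curves $N_1,\ldots,N_v$, with isomorphisms $\phi_i:N_i\to N$ in $\sG$, such that every critical curve isomorphic to $N$ in $\sG$ is a shift of some $N_i$. Choose $L$ so that the $\phi_i$ and a finite set of generators of $\Gamma$ are $L$-good.

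To prove the lemma we may assume that $s=0$. Let $\iota:N\to N'$ be the inclusion, and write $N'=N_i(u)$. Then $(u,\phi_i(u)\iota)\in\Gamma$, so $\iota$ is $L$-good. Thus the restriction of $\iota$ to some subobject of $N$ has its cokernel in $\sZ_L$, and $N'/N$ is a quotient of this cokernel.
\end{proof}

We come to the main result of this section.

\begin{proposition}\label{prop-infinite}
If $N$ is a critical curve in $\rqgr B$, then $\End_\sG(N)$ is infinite.
\end{proposition}

\begin{proof}
Suppose that it is finite, and let $L$ be given by Lemma~\ref{lem-height}. By Lemma~\ref{lem-miss}, there is an $a\in B_n$ such that $M=M_a$ has no nonzero map to a point of degree at most $L$. By Lemma~\ref{lem-quot}, there is a $\beta$ such that every quotient of $M$ has $\chi\geq-\beta$.

For each $s\geq0$, the sequence \eqref{eq-Ma} gives
\[ \sum_i(-1)^i\dim_F\Ext^i(M,N(-s))=\chi(N(-s))-\chi(N(n-s))=-n\,e(N)<0. \]
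These $\Ext$ groups vanish for $i>2$, so there is a nonsplit extension
\begin{equation}\label{eq-ext}
0\to N(-s)\to E_s\to M\to0.
\end{equation}
Among the quotients of $E_s$ of positive multiplicity, choose one, $G_s$, for which the slope $\mu_s=\chi(G_s)/e(G_s)$ is least. This is possible by Lemma~\ref{lem-quot}. Every $G'\subseteq G_s$ then satisfies $\chi(G')\leq\mu_se(G')$. In particular, $G_s$ is pure. Moreover $\mu_s\leq\chi(E_s)/e(E_s)$, which tends to $-\infty$ with $-s$.

Let $s$ be large. Then $G_s$ is not a quotient of $M$. Hence the map $N(-s)\to G_s$ is nonzero, and so injective. Let $N_s$ be the saturation of $N(-s)$ in $G_s$; this is a critical curve.

We claim that $N_s\neq G_s$. Otherwise $G_s/N(-s)$ is a quotient of $M$ whose composition factors, by Lemma~\ref{lem-height}, have degree at most $L$. By the choice of $a$, this quotient is zero. Then $E_s\to G_s\cong N(-s)$ splits \eqref{eq-ext}, a contradiction. Thus $R_s=G_s/N_s$ is a quotient of $M$ of positive multiplicity, and $\chi(R_s)\geq-\beta$.

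Choose $t_s\in\zed$ with $0\leq\mu_s+t_s<1$, so that $t_s\to\infty$. The curve $G_s(t_s)$ has multiplicity at most $e(E_0)$ and nonnegative Euler characteristic, and its subobjects have $\chi\leq e(E_0)$. By Lemma~\ref{lem-bounded}, infinitely many of the $G_s(t_s)$ are isomorphic to a single curve $G$. On the other hand,
\[ \chi(R_s(t_s))\geq t_s-\beta\to\infty. \]
So the $N_s(t_s)$ give infinitely many distinct saturated subobjects of $G$. Each of them is isomorphic in $\sG$ to a shift of $N$.

Since $G$ has finite length in $\sG$, infinitely many of these subobjects are isomorphic in $\sG$ to the same $N(u)$. Thus $\Hom_\sG(N(u),G)$ is infinite. But it is a finite-dimensional vector space over $\End_\sG(N(u))\cong\End_\sG(N)$, which is finite. This contradiction completes the proof.
\end{proof}

We now return to $A$ and $X=\rqgr A$.

\begin{corollary}\label{cor-finite}
(1) For every point $p\in X$, there is a $\pi>0$ with $p(\pi)\cong p$.

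(2) Every critical curve $N\in X$ has finite gonality.

(3) Every critical curve $N\in X$ has a nonzero subobject $N'$ that admits an injection $N'(-\pi)\to N'$ for some $\pi>0$.
\end{corollary}

\begin{proof}
After enlarging $F$, the given object comes from a point, respectively a critical curve, in $\rqgr B$. It suffices to prove the statements there. Part (1) holds because there are finitely many points of each degree, and (2) follows from Proposition~\ref{prop-infinite}.

For (3), note that the intersection of two nonzero subobjects of $N$ is nonzero. If $N$ had a minimal nonzero subobject $N_0$, then $\End_\sG(N)=\Hom(N_0,N)$ would be finite. So $N$ has an infinite strictly descending chain of subobjects. By Lemma~\ref{lem-bounded}, two members $N''\subsetneq N'$ of the chain satisfy $N''\cong N'(-\pi)$ for some $\pi$. Since $\chi(N'')<\chi(N')$, we have $\pi>0$.
\end{proof}

\section{Gonality and annihilators}\label{sec-gonality}

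In this section we show that every curve is annihilated by a nonzero ideal, and that $D(A)$ satisfies a polynomial identity as soon as infinitely many curves have bounded gonality. We then bound the gonality of a curve in terms of its zero-dimensional quotients.

We will often use the following observation. An ideal $J$ is finitely generated as a left ideal. So for a right module $M$, the graded vector space $M\otimes_AJ$ is a quotient of a finite sum of shifts of $M$. Together with the symmetric statement, this gives
\begin{equation}\label{eq-tensor}
\dim(M\otimes_AJ)\leq\dim M,\qquad\dim(J\otimes_AM')\leq\dim M'
\end{equation}
for finitely generated right modules $M$ and left modules $M'$.

For $\delta\in\{0,1\}$, call a finitely generated module {\em $\delta$-critical} if it has dimension $\delta$ and all its proper quotients have smaller dimension. The $0$-critical modules represent the points, and the $1$-critical modules represent the critical curves. A finitely generated module of dimension at most 1 has a finite filtration whose factors are $1$-critical, $0$-critical, or finite-dimensional.

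Let $N$ be $\delta$-critical, and let $J$ annihilate a nonzero submodule $N'$. Then $NJ$ is a quotient of $(N/N')\otimes_AJ$, so it has dimension less than $\delta$ and is zero. Thus all nonzero submodules of $N$ have the same annihilator. This annihilator is a prime ideal, which we denote by $P(N)$. It depends only on the image of $N$ in $X$, up to shift. When $\delta=1$ it depends only on the image of $N$ in $\sG$, up to shift.

Let $N$ be a critical curve, and put
\[ \Gamma_m(N)=H^0(N(m))\subseteq\widetilde N_m=\Hom_{X/\sZ}(\sO(-m),N). \]
Then $\widetilde N=\bigoplus_m\widetilde N_m$ is a graded $(\End_\sG(N),A)$-bimodule.

\begin{lemma}\label{lem-rank}
Let $N$ be a critical curve of gonality $g$. There is a commutative subfield $K\supseteq k$ of $\End_\sG(N)$ such that $\dim_KK\Gamma_m(N)\leq g$ for all $m$.
\end{lemma}

\begin{proof}
Choose $f:N'\to N$ as in the definition of gonality. Then $f$ is a nonscalar element of the division algebra $\End_\sG(N)$, so it is transcendental over $k$. Put $K=k(f)$.

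The subspace $\Gamma_m(N')$ has codimension at most $g$ in $\Gamma_m(N)$, and $f\Gamma_m(N')\subseteq\Gamma_m(N)$. Hence
\[ \dim_k\sum_{i=0}^uf^i\Gamma_m(N)\leq\dim_k\Gamma_m(N)+ug. \]
If $\Gamma_m(N)$ contains $j$ elements that are independent over $K$, then the left side is at least $j(u+1)$. Letting $u$ grow gives $j\leq g$.
\end{proof}

\begin{proposition}\label{prop-ann}
If $M$ is a finitely generated left or right module with $\dim M\leq1$, then $\dim(A/\ann M)=\dim M$.
\end{proposition}

\begin{proof}
By symmetry we may assume that $M$ is a right module. Clearly $\dim M\leq\dim(A/\ann M)$. The product of the annihilators of the factors in a filtration of $M$ kills $M$. So by \eqref{eq-tensor} it suffices to prove the reverse inequality for critical modules.

Let $p$ be a point. By Corollary~\ref{cor-finite}(1), the module $\bigoplus_mH^0(p(m))$ is periodic. So $P(p)$ is the intersection of the annihilators of finitely many of its elements, and $\dim A/P(p)\leq0$.

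Now let $N$ be a critical curve. Replacing $N$ by a subobject, we may assume by Corollary~\ref{cor-finite}(3) that there is an injection $N(-\pi)\to N$. By Corollary~\ref{cor-finite}(2), $g=\gon N$ is finite. Let $I_m$ be the right ideal of elements that kill $\Gamma_m(N)$. By Lemma~\ref{lem-rank}, $I_m$ is the annihilator of at most $g$ elements of $\Gamma_m(N)$. Thus $A/I_m$ has no nonzero submodule of dimension at most 0, and $e(A/I_m)\leq g\,e(N)$.

The injection gives $I_m\supseteq I_{m+\pi}$. If this inclusion is strict, then $e(A/I_m)<e(A/I_{m+\pi})$. So each chain $I_m\supseteq I_{m+\pi}\supseteq\cdots$ stabilizes. Therefore $P(N)=\bigcap_{m\geq0}I_m$ is a finite intersection, and $\dim A/P(N)\leq1$.
\end{proof}

\begin{proposition}\label{prop-criterion}
Suppose that for some $g$ there are infinitely many primes of the form $P(N)$, with $N$ a critical curve and $\gon N\leq g$. Then $D(A)$ is finite-dimensional over its center.
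\end{proposition}

\begin{proof}
Choose such curves $N_1,N_2,\ldots$ with distinct primes, and shift them so that $\chi(N_i)>0$. Let $K_i$ be the field given by Lemma~\ref{lem-rank}. Then
\[ U^{(i)}=\bigoplus_{m\geq0}K_i\Gamma_m(N_i) \]
is a graded $(K_i,A)$-bimodule whose graded pieces have dimension between $1$ and $g$ over $K_i$.

Let $0\neq c\in A_n$ with $n>0$. The kernel of $c$ on $(\widetilde{N_i})_m$ is $\Hom_\sG(M_c(-m),N_i)$. It vanishes unless $N_i$ is a shift of one of the composition factors of $M_c$ in $\sG$. So $c$ acts injectively on $U^{(i)}$ for all but finitely many $i$.

Fix a nonprincipal ultrafilter. Let $K$ be the ultraproduct of the $K_i$, and let $U$ be the degreewise ultraproduct of the $U^{(i)}$. Then $U$ is a graded $(K,A)$-bimodule on which every nonzero homogeneous element of $A$ acts injectively, and $1\leq\dim_KU_m\leq g$ for $m\geq0$. Choose $m$ with $\dim_KU_m$ maximal. Then $U_mc=U_{m+n}$ for every nonzero $c\in A_n$. So if $Q$ is the graded quotient ring of $A$, we have $(U\otimes_AQ)_m=U_m$.

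Thus $U_m$ is a nonzero $(K,D(A))$-bimodule of finite dimension over $K$. It follows that $D(A)$ embeds in a matrix ring over $K$. By Kaplansky's theorem, it is finite-dimensional over its center.
\end{proof}

The next result is the source of uniformity. Sections of $N$ that are independent over its rational functions generate a curve whose Euler characteristic drops at each zero-dimensional quotient of $N$. Lemma~\ref{lem-genus} limits the total drop. The important feature is that $t$ does not depend on $L$.

\begin{proposition}\label{prop-wronskian}
Let $e$ and $L$ be positive integers, and put $t=13Ce^2$. There is a constant $g(e,L)$ with the following property. Let $N$ be a critical curve with $e(N)\leq e$. Suppose that there is an epimorphism
\[ N\to Z_1\oplus\cdots\oplus Z_t,\qquad Z_i\in\sZ,\quad L\leq\deg Z_i\leq2L. \]
Then $\gon N\leq g(e,L)$.
\end{proposition}

\begin{proof}
Put $j=4L$, and shift $N$ so that $j\leq\chi(N)<j+e$. Choose linearly independent sections $s_1,\ldots,s_j\in H^0(N)$. For $i\leq j$, let $W_i$ be the image of $(s_1,\ldots,s_i):\sO\to N^i$.

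Suppose first that $e(W_j)=j\,e(N)$, so that $N^j/W_j\in\sZ$. Put $z_i=\deg Z_i$. The images of the sections in $H^0(Z_i)$ span a space of dimension at most $z_i$. So the image of $W_j$ in $Z_i^j$ embeds in $Z_i^{z_i}$, and has degree at most $z_i^2$. Since $N^j$ maps onto $\bigoplus_iZ_i^j$, we obtain
\[ \deg(N^j/W_j)\geq\sum_{i=1}^tz_i(j-z_i)\geq3tL^2. \]
By Lemma~\ref{lem-genus},
\[ -C(je)^2\leq\chi(W_j)\leq j(j+e)-3tL^2. \]
Dividing by $L^2$ gives $3t\leq16+4e+16Ce^2\leq36Ce^2$, contrary to the choice of $t$.

Hence there is a least $i\leq j$ with $e(W_i)<i\,e(N)$, and $i\geq2$. The kernel of the projection $W_i\to W_{i-1}$ is a subobject of $N$ of multiplicity less than $e(N)$, so it is zero. Therefore $s_i=h\circ(s_1,\ldots,s_{i-1})$ for some map $h:W_{i-1}\to N$. We have $N^{i-1}/W_{i-1}\in\sZ$, and by Lemma~\ref{lem-genus} its degree is at most
\[ g(e,L)=j(j+e)+C(je)^2. \]

For $l<i$, let $N_l$ be the intersection of $W_{i-1}$ with the $l$'th summand of $N^{i-1}$. Then $N/N_l$ lies in $\sZ$ and has degree at most $g(e,L)$. Suppose that for each $l$ the restriction of $h$ to $N_l$ is a scalar multiple $\lambda_l$ of the inclusion $N_l\subseteq N$. Then $h-\sum_l\lambda_l\mathrm{pr}_l$ vanishes on $\bigoplus_lN_l$, so its image lies in $\sZ$ and is zero. This gives $s_i=\sum_l\lambda_ls_l$, contradicting the independence of the sections. So some $h|_{N_l}$ is nonscalar, and $\gon N\leq g(e,L)$.
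\end{proof}

\section{Prime ideals}\label{sec-primes}

To apply Proposition~\ref{prop-wronskian}, we need a supply of curves of fixed multiplicity in general position. In this section we construct them from Proposition~\ref{prop-ann}.

Call a prime $P$ a {\em curve prime} if $\dim A/P=1$, and a {\em point prime} if $\dim A/P=0$. Let $P$ be of either kind. By the graded Goldie theorem \cite{GS}, every nonzero ideal of $A/P$ contains a homogeneous regular element. Inverting the homogeneous regular elements gives a graded simple, graded artinian ring $Q(A/P)$. If $a$ has positive degree and is regular modulo $P$, then comparing Hilbert polynomials shows that $A/(aA+P)$ and $A/(Aa+P)$ have smaller dimension than $A/P$.

It follows that an ideal properly containing $P$ defines a factor ring of smaller dimension. So a nonzero ideal $I$ lies in only finitely many curve primes, as they are minimal over it. Likewise, if $\dim A/I\leq0$ then $I$ lies in only finitely many point primes.

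We call a module {\em small} if its dimension is at most 0. If $M/MP_i$ is small for $1\leq i\leq u$, then $M/MP_1\cdots P_u$ is small, by \eqref{eq-tensor}. The same holds for left modules. In particular, if a nonzero ideal $I$ lies in no curve prime, then $A/I$ is small.

\begin{lemma}\label{lem-regular}
There is an $n>0$ such that, for every finite set of curve primes and point primes, some nonzero element of $A_n$ is regular modulo all of them.
\end{lemma}

\begin{proof}
Suppose that $a,a'\in A_m$ and that $a$ is regular modulo $P$. The element $a^{-1}a'$ lies in the artinian algebra $Q(A/P)_0$, so it has only finitely many eigenvalues in $k$. Hence $a+\lambda a'$ and $a'+\lambda a$ are regular modulo $P$ for all but finitely many $\lambda\in k$. By induction, if $A_m$ contains a regular element modulo each of finitely many primes separately, then it contains one element that is regular modulo all of them. Taking powers, we see that any finite set of primes admits a common regular element of some positive degree. It remains to find one degree that works for each single prime.

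Choose a nonzero homogeneous $a_0$ of positive degree, and let $I=\ann(A/a_0A)$. This is nonzero by Proposition~\ref{prop-ann}. If $I\not\subseteq P$, then $a_0A$ contains an element that is regular modulo $P$, and so $a_0$ is regular modulo $P$.

Choose $a_1$ of positive degree that is regular modulo the curve primes containing $I$. Since $I$ contains a product of its minimal primes, $A/(I+a_1A)$ is small. Let $I'$ be its annihilator, so that $A/I'$ is small. As before, $a_1$ is regular modulo every prime that contains $I$ but not $I'$.

Finally, choose $a_2$ of positive degree that is regular modulo the point primes containing $I'$. Modulo each curve prime or point prime, one of $a_0,a_1,a_2$ is regular. Now replace these elements by powers having a common degree $n$.
\end{proof}

We fix this $n$ for the rest of the paper.

\begin{lemma}\label{lem-degree}
If $I$ is a nonzero ideal, then the points $p$ with $I\subseteq P(p)$ have bounded degree.
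\end{lemma}

\begin{proof}
Each such $P(p)$ contains one of the finitely many minimal primes $P$ over $I$, and then $p$ is a quotient of $A/P$ in $X$. If $P$ is a point prime, this bounds $\deg p$. So assume that $P$ is a curve prime.

The ring $Q(A/P)$ is a graded matrix ring over a graded division ring $\Delta$ \cite{NV}. We have $\Delta_0\neq k$, since otherwise the Hilbert function of $A/P$ would be bounded. Let $x$ be a scalar matrix whose entry lies in $\Delta_0\smallsetminus k$. Then $x-\lambda$ is invertible for every $\lambda\in k$. Write $x=a_0a_1^{-1}$ with $a_0,a_1\in A_m$; necessarily $m>0$. Every nontrivial linear combination of $a_0$ and $a_1$ is regular modulo $P$.

The spaces $H^0(p)$ and $H^0(p(m))$ have the same positive dimension, and $k$ is algebraically closed. So some nontrivial combination $a$ kills a nonzero section of $p$. Thus $p$ is a quotient of $A/(aA+P)$, which has degree $m\,e(A/P)$.
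\end{proof}

\begin{lemma}\label{lem-avoid}
Let $U$ be a finite set of curve primes. There is a nonzero $b\in A_n$ such that the annihilator of the left module $A/Ab$ lies in no member of $U$.
\end{lemma}

\begin{proof}
For ideals $J$ and $J'$, write $J\preceq J'$ if $(J+J')/J'$ is small. By \eqref{eq-tensor}, this relation is preserved under multiplication by ideals on either side. Moreover, if $J\preceq J'$ and $M$ is a finitely generated left module with $J'M$ small, then $JM$ is small.

For each curve prime $P$, fix a nonzero homogeneous $x\in P$. Put $P^+=\ann(A/xA)$, a nonzero ideal contained in $P$. We claim that
\begin{equation}\label{eq-commute}
P'P\preceq PP'\quad\text{for every curve prime $P'$ not containing $P^+$.}
\end{equation}
Indeed, $P/(xA+PP')$ is killed by $P^++P'$, so it is small. The image of $xA$ in $P/PP'$ is a quotient of a shift of $A/P'$. Thus $e(P/PP')\leq e(A/P')$. On the other hand, $P/(P\cap P')\cong(P+P')/P'$ has multiplicity $e(A/P')$. So $(P\cap P')/PP'$ is small, and \eqref{eq-commute} follows.

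Put $U_0=U$. Let $U_{j+1}$ be the set of curve primes that contain $P^+$ for some $P\in U_j$. These sets are finite, and $U_j\subseteq U_{j+1}$. By Lemma~\ref{lem-regular}, choose a nonzero $b\in A_n$ that is regular modulo each member of $U_{nd}$. Put $M=A/Ab$.

Since $e(M)=nd$, a filtration of $M$ has at most $nd$ factors that are $1$-critical. By Proposition~\ref{prop-ann} and \eqref{eq-tensor}, there are curve primes $P_1,\ldots,P_u$, with $u\leq nd$, such that $P_1\cdots P_uM$ is small. For some $j$ with $0\leq j\leq nd$, none of the $P_i$ lies in $U_{j+1}\smallsetminus U_j$. By \eqref{eq-commute}, we may then move each $P_i\in U_j$ to the right of all the $P_i\notin U_j$. So $J'J''M$ is small, where $J''$ is a product of primes in $U_j$ and $J'$ is a product of curve primes outside $U_j$.

By the choice of $b$, the module $M/J''M$ is small. Hence $J'M$ is small. Its annihilator $J$ has $A/J$ small, and $JJ'\subseteq\ann M$. No member of $U$ contains $J$ or a factor of $J'$. So no member of $U$ contains $\ann M$.
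\end{proof}

\section{Polynomial identities}\label{sec-PI}

We now combine the preceding results to prove Theorem~\ref{ithm}.

\begin{theorem}\label{thm-D}
If $A$ is a surface over $\Fbar$, then $D(A)$ is finite-dimensional over its center.
\end{theorem}

\begin{proof}
Put $e=nd$ and $t=13Ce^2$. By Lemma~\ref{lem-avoid}, we can successively choose $b_1,\ldots,b_t\in A_n$ so that no curve prime contains two of the nonzero ideals
\[ I_i=\ann(A/Ab_i). \]
Thus $A/(I_i+I_j)$ is small for $i\neq j$. By Lemma~\ref{lem-degree}, there is an $L\geq1$ such that $\deg p\leq L$ whenever $P(p)$ contains some $I_i$. Let $g=g(e,L)$ be given by Proposition~\ref{prop-wronskian}.

Suppose that the theorem is false. Then by Proposition~\ref{prop-criterion}, the following primes are finite in number:
\begin{enumerate}
\item[(a)] the primes $P(N)$, where $N$ is a critical curve with $\gon N\leq g$;
\item[(b)] the curve primes containing some $I_i$;
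\item[(c)] the point primes containing some $I_i+I_j$ with $i\neq j$.
\end{enumerate}
Choose a nonzero $a\in A_n$ that is regular modulo all of them. Let $N$ be a $1$-critical quotient of the module $M_a$. Then $e(N)\leq e$. Since $N$ is a quotient of $A/(aA+P(N))$, the element $a$ is not regular modulo the curve prime $P(N)$. So $P(N)$ is not of type (a) or (b). In particular, $\gon N>g$.

As $I_i\not\subseteq P(N)$, we have $NI_i^L\neq0$, and so $N/NI_i^L\in\sZ$. From $I_i\subseteq Ab_i$ we get $I_i^L\subseteq Ab_i^L$. Hence for $m\gg0$,
\[ \dim_k(N/NI_i^L)_m\geq\dim_kN_m-\dim_kN_{m-nL}=nL\,e(N)\geq L. \]
Each composition factor $p$ of $N/NI_i^L$ has $I_i\subseteq P(p)$, and so has degree at most $L$. Therefore $N/NI_i^L$ has a quotient $Z_i$ in $X$ with $L\leq\deg Z_i\leq2L$.

We claim that $N\to Z_1\oplus\cdots\oplus Z_t$ is an epimorphism. If not, there are a point $p$ and maps $Z_i\to p$, not all zero, whose sum vanishes on $N$. Since $N$ maps onto each $Z_i$, at least two of these maps are nonzero. So $P(p)$ is of type (c), and $A/(aA+P(p))$ is finite-dimensional. But $p$ is a quotient of $M_a$, and hence of $A/(aA+P(p))$. This is absurd, and the claim follows.

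Now Proposition~\ref{prop-wronskian} gives $\gon N\leq g$, a contradiction.
\end{proof}

It remains to pass from the function field to the whole ring.

\begin{theorem}\label{thm-PI}
If $A$ is a surface over $\Fbar$, then $A$ satisfies a polynomial identity. The center of $D(A)$ is a finitely generated field of transcendence degree 2.
\end{theorem}

\begin{proof}
Write $D=D(A)$, and let $K$ be its center. Since $A_m\neq0$ for all large $m$, the graded quotient ring has the form $Q=D[z,z^{-1};\sigma]$, where $\deg z=1$ and $\sigma(y)=zyz^{-1}$.

We first note that if $s$ is a positive multiple of $n$, then the left module $A/AA_s$ is finite-dimensional. Otherwise it has a $\delta$-critical quotient, whose annihilator $P$ satisfies $\dim A/P=\delta$. By Lemma~\ref{lem-regular}, some $b\in A_s$ is regular modulo $P$. The critical quotient is then a quotient of $A/(Ab+P)$, which has dimension less than $\delta$.

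We claim that every $x\in K$ has a finite $\sigma$-orbit. Write $x=ac^{-1}$ with $a,c\in A$ homogeneous of positive degree, and let $I=\ann(A/cA)$. Then $I\neq0$ and $xI\subseteq A$. Fix a nonzero $w\in I_m$ for some $m$. Since $xq=q\sigma^{-s}(x)$ for all $q\in Q_s$, we have
\[ A_s\,\sigma^{-s}(x)w=xA_sw\subseteq xI\subseteq A. \]
If $s$ is a positive multiple of $n$, it follows that $\sigma^{-s}(x)w$ lies in
\[ \{y\in Q_m\mid A_{\geq l}\,y\subseteq A\text{ for some }l\}. \]
This space embeds in $H^0(\sO(m))$, computed for left modules, so it is finite-dimensional. Thus the elements $\sigma^{-s}(x)$, for these $s$, span a finite-dimensional $k$-space, on which $\sigma^{-n}$ acts invertibly. Every invertible matrix over $\Fbar$ has finite order, and the claim follows.

By Theorem~\ref{thm-D}, $D$ has a finite basis $v_1,\ldots,v_r$ over $K$. Let $a_1,\ldots,a_l$ be homogeneous generators of $A$. Consider the coordinates, in this basis, of the elements
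\[ 1,\qquad v_iv_j,\qquad\sigma^{\pm1}(v_i),\qquad a_iz^{-\deg a_i}. \]
Their $\sigma$-orbits generate a finitely generated subfield $K'\supseteq k$ of $K$, on which some power $\sigma^\pi$ acts trivially. The span $D'=\sum_iK'v_i$ is a $\sigma$-stable division algebra with center $K'$, and $A\subseteq D'[z,z^{-1};\sigma]$. Hence $D'=D$ and $K'=K$.

By the Skolem--Noether theorem, $\sigma^\pi$ is conjugation by some $u\in D$. The element $y=u^{-1}z^\pi$ centralizes $D$. So $Q$ is a free module of finite rank over the commutative subring $K[y,y^{-1}]$, and it satisfies a polynomial identity. Finally, the GK-dimension of a finitely generated PI domain is the transcendence degree of the center of its quotient division ring \cite[Chapter~10]{KL}. This degree is $\operatorname{tr.deg}_kK+1$, so $\operatorname{tr.deg}_kK=2$.
\end{proof}

Recall that an Artin--Schelter regular algebra $S$ is {\em Cohen--Macaulay} if
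\[ \min\{i\mid\Ext^i_S(M,S)\neq0\}=\GK S-\GK M \]
for every nonzero finitely generated left or right module $M$. Here $\Ext_S$ is taken in the module category.

\begin{corollary}\label{cor-regular}
Let $S$ be a noetherian, Cohen--Macaulay, Artin--Schelter regular algebra over $\Fbar$ with Hilbert series $(1-t)^{-r}$. Then every graded factor domain $A$ of $S$ with $\GK A=3$ is a surface, and so satisfies a polynomial identity.
\end{corollary}

\begin{proof}
The $\chi$ conditions and finite cohomological dimension pass from $S$ to $A$, and the cohomology of an $A$-module may be computed over $S$ \cite[Section~8]{AZ}. Thus $A$ has a balanced dualizing complex.

The algebra $S$ has global dimension $r$ and Gorenstein parameter $r$. By \cite[Theorem~8.1]{AZ}, $\chi(S(m))=\binom{m+r-1}{r-1}$ for all $m\in\zed$, where the binomial coefficient is read as a polynomial in $m$. Finite free resolutions now give (S1). By local duality, for $i\geq1$ the space $H^i(M)$ is dual to a graded piece of $\Ext_S^{r-i-1}(M,S)$. This vanishes when $i>\GK M-1=\dim M$, which gives (S2).
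\end{proof}

The conclusion of Theorem~\ref{thm-D} extends to a whole graded Morita class. Let $A$ be a surface over $\Fbar$, and let $A'$ be a $\zed$-graded algebra of right uniform dimension 1 with $\rgr A'\simeq\rgr A$. By \cite[Proposition~5.1]{Si}, $A'$ is a right Ore domain with the same function field as $A$. So this function field is finite-dimensional over its center.

We close by showing that the restrictions on the field and on the growth are both needed.

\begin{example}\label{eg-sharp}
Let $k$ be an algebraically closed field that is not algebraic over a finite field. Choose $q\in k^\times$ that is not a root of unity. The skew polynomial ring on $x,y,z$, with $yx=qxy$ and $z$ central, is a surface. Its function field is the quotient division ring of the quantum plane, which is infinite-dimensional over its center.

Now let $k=\Fbar$, and let $E$ be an elliptic curve over $k$. Let $\sigma$ be the automorphism $(x,y)\mapsto(x,x+y)$ of $E\times E$, and let $\mathcal L$ be an ample invertible sheaf. By \cite{AV}, the twisted homogeneous coordinate ring $B(E\times E,\mathcal L,\sigma)$ is a noetherian domain of GK-dimension 5, and its category $\mathrm{qgr}$ is that of coherent sheaves on $E\times E$. It satisfies no polynomial identity, because $\sigma$ has infinite order. Thus in Theorem~\ref{thm-PI} it is not enough for $\rqgr A$ to be two-dimensional. The growth of $A$ enters through the linearity of $\chi(N(m))$, which is what places the extensions \eqref{eq-ext} in a bounded family.
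\end{example}

\end{document}
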